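\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem*{question}{Question}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\P{\mathbb P}\def\D{\mathbb D}\def\Z{\mathbb Z}
\def\Cr{\mathcal C}\def\Po{\mathcal P}\def\U{\mathcal U}\def\W{\mathcal W}
\def\End{\mathrm{End}}\def\Rat{\mathrm{Rat}}\def\bif{\mathrm{bif}}
\def\supp{\mathrm{supp}}\def\dist{\mathrm{dist}}\def\cv{\mathrm{cv}}
\def\eps{\varepsilon}\def\la{\lambda}\def\om{\omega}\def\ga{\gamma}\def\ka{\kappa}

\title[Wandering Fatou components are locally dense]
{Wandering Fatou components are locally dense among endomorphisms of $\P^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

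\begin{document}

\begin{abstract}
For all $k\ge2$ and $d\ge2$, we construct an open set of degree $d$ holomorphic
endomorphisms of $\P^k$ in which the maps with a wandering Fatou component are dense.
Birkhoff averages diverge on these components. The open set accumulates on the suspension
of every rational map in the support of the bifurcation measure. The proof uses a transversality property, similar to the
large scale condition of Astorg, Gauthier, Mihalache and Vigny, for the Cantor sets of
critical points that a Misiurewicz rational map acquires when it is perturbed in $\P^k$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\End_d(\P^k)$ be the space of holomorphic endomorphisms of degree $d\ge2$ of the
complex projective space $\P^k$, and write $\Rat_d$ when $k=1$. The \emph{Fatou set} of an
endomorphism $F$ is the largest open set on which its iterates form a normal family. A
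connected component of this set is \emph{wandering} if its forward images lie in pairwise
distinct components. Sullivan \cite{Su} proved that there is no such component when $k=1$.

Two mechanisms are known to produce wandering components in higher dimension. The first one
is parabolic implosion. It was used by Astorg, Buff, Dujardin, Peters and Raissy
\cite{ABDPR} to obtain the first examples in $\P^2$, see also \cite{ABP,ABT}. These maps
have a parabolic cycle. The second one is due to Berger and Biebler \cite{BB}, who built on
work of Colli and Vargas \cite{CV} and of Kiriki and Soma \cite{KS} in smooth dynamics.
They found wandering components for a dense subset of an open set of \emph{real} H\'enon
maps of degree $6$. In both cases, the examples satisfy an analytic relation which fails
for a general complex parameter. To our knowledge, the following question has remained
open in every dimension and degree.

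\begin{question}
Are the maps with a wandering Fatou component dense in some non-empty open subset of
$\End_d(\P^k)$?
\end{question}

A related problem concerns statistics. A point $q$ has \emph{historic behaviour} if the
measures $\frac1n\sum_{j<n}\delta_{F^j(q)}$ do not converge. Takens \cite{Ta} asked for
persistent classes of smooth systems in which such points form a set of positive Lebesgue
measure. The papers \cite{KS,BB} provide such classes with real parameters.

Our answer starts from rational maps which bifurcate in as many ways as possible. The
moduli space of degree $d$ rational maps carries the \emph{bifurcation measure}
$\mu_\bif=(dd^cL)^{2d-2}$, where $L$ is the Lyapunov exponent of the measure of maximal
entropy. We write points of $\P^k$ as $[z:y]$ with $z\in\C^2$ and $y\in\C^{k-1}$, and we let
$y^{[d]}$ be the vector of $d$-th powers of the coordinates of $y$. If $G$ is a homogeneous
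lift of $g\in\Rat_d$, we call $[z:y]\mapsto[G(z):y^{[d]}]$ a \emph{suspension} of $g$.

\begin{Theorem}\label{tm:main}
Let $k\ge2$ and $d\ge2$. There is a non-empty open set $\W\subset\End_d(\P^k)$ such that
\begin{enumerate}
\item every map in a dense subset of $\W$ has a wandering Fatou component, all of whose
points have historic behaviour;
\item every map in a residual subset of $\W$ has infinitely many attracting cycles.
\end{enumerate}
The closure of $\W$ contains the suspensions of all $g\in\Rat_d$ with
$[g]\in\supp(\mu_\bif)$.
\end{Theorem}

Item (1) is the main point. Item (2), the Newhouse phenomenon \cite{Ne}, is a by-product of
the proof. Buzzard \cite{Bu} established this phenomenon on $\P^2$ in sufficiently large
degree, and Biebler \cite{Bi} for automorphisms of $\C^3$ of low degree. Since
$\supp(\mu_\bif)$ has positive volume by \cite[Theorem 1]{AGMV}, we also obtain the
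following contrast with Sullivan's theorem.

\begin{Corollary}\label{cor:measure}
Let $k\geq 2$ and $d\ge2$. For a set of positive Lebesgue measure of maps $g\in\Rat_d$, the
suspensions of $g$ are limits of endomorphisms of $\P^k$ with a wandering Fatou component.
\end{Corollary}

The setting of Misiurewicz maps in $\supp(\mu_\bif)$ comes from Astorg, Gauthier, Mihalache and Vigny \cite{AGMV}.
Transversality and expansion along the critical orbits imply their \emph{large scale
condition}: at suitable times, the critical orbits send a tiny set of parameters onto a
polydisk of fixed size. In \cite{AGMV}, and later in higher dimension in \cite{AB}, this
serves to locate the support of a bifurcation measure. Here we use a similar property to steer orbits, and
we use it infinitely many times on the same map.

We perturb the suspension of a strongly Misiurewicz map into a family $(F_\la)$. Near a
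critical point of $g$, the map $F_\la$ folds a Cantor set of unstable disks, which we call
\emph{strands}, and each strand carries a critical point of its own. We select six groups
of strands, called \emph{types}. A \emph{passage} consists of an itinerary which arrives at
the fold and an itinerary which leaves it. It comes with a function $R(\la;u')$ which
vanishes when the corresponding critical point follows the second itinerary and ends at the
abscissa $u'$. These notions, the radii $r,\eps_1$ and the open set of parameters $\U_\eps$
are defined in Sections~\ref{sec:skew} and~\ref{sec:LS}. The transversality
property that we need is uniform over all itineraries.

\begin{Theorem}\label{tm:LS}
There is $C_1>0$ such that the following holds for $\eps$ small enough. Consider at most six
passages of distinct types, with functions $R_j$, and holomorphic maps
$p_j:\{|\la|<\eps_1\}\to\D(0,r)$. Let $\la\in\U_\eps$ and $0<\delta\le\eps$ satisfy
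$|R_j(\la;p_j(\la))|\le\delta$ for all $j$. Then there is $\la'$ with
$|\la'-\la|\le C_1\delta$ and $R_j(\la';p_j(\la'))=0$ for all $j$.
\end{Theorem}

To apply it again and again, we need new critical relations at every parameter that we
reach. Let $X_\ga$ be the hyperbolic set of points whose $g$-orbit stays at distance at
least $\ga$ from the critical points.

\begin{Theorem}\label{tm:tangency}
If $\ga$, and then $\eps$, are small enough, then for every $\la\in\U_\eps$ and every type,
the image under $F_\la$ of some strand of this type is tangent to the stable leaf of a point
$\xi\in X_\ga$ lying within $\eps$ of the critical value.
\end{Theorem}

The argument runs as follows.
\begin{itemize}
\item We first deform the suspension into a skew product $F_0$ which contracts the fibers at
a small rate $\ka$. Similar skew products appear in the construction of attractors by
Jonsson and Weickert \cite{JW}. Only then do we let the fiber act on the base, with a
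strength $\eps\ll\ka$.
\item The critical values then form a Cantor set which is uniformly perfect, with a constant
that does not depend on $\eps$ or $\ga$. A Schmidt game, in the spirit of McMullen
\cite{Mc}, shows that it meets $X_\ga$. This replaces the gap lemmas of \cite{Ne,Bu}, and it
is compatible with an arbitrarily strong contraction.
\item Three strands over the same critical point of $g$ can be moved independently. Two
critical points thus give six independent relations, which is why degree $2$ is enough.
\item We join each tangency to the next one, and we keep the last six relations exact while
moving the parameter. This scheme, with itineraries of geometrically growing lengths, is
borrowed from Berger and Biebler \cite{BB}, who use five real tangencies. No result of
\cite{BB} is needed.
\end{itemize}
We make no claim about polynomial automorphisms.

\subsection*{Structure of the paper}
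Section~\ref{sec:basics} contains the one-dimensional facts. In Section~\ref{sec:skew} we
construct $F_0$ and study its perturbations. Theorem~\ref{tm:LS} is proved in
Section~\ref{sec:LS}, and Theorem~\ref{tm:tangency} in Section~\ref{sec:tangency}.
Section~\ref{sec:chains} builds infinite chains of critical relations, and
Section~\ref{sec:proofs} concludes.

\section{Basics on strongly Misiurewicz maps}\label{sec:basics}

\subsection{Transversality and expansion}
We use the metric $|du|/(1+|u|^2)$ on $\P^1$. For $g\in\Rat_d$, let $\Cr$ be the critical
set and $\Po=\bigcup_{n\ge1}g^n(\Cr)$. Let $\mathcal X$ be the set of maps with simple
critical points, such that $\Po$ is finite and disjoint from $\Cr$, and which are not
flexible Latt\`es maps. For $g\in\mathcal X$, all cycles are repelling and the Julia set is
$\P^1$. If $c\in\Cr$, the point $g(c)$ can be followed holomorphically near $g$ in two
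ways, as a critical value and as a preperiodic point. Let $\tau_c$ be the differential at
$g$ of the difference of these two continuations, in a local coordinate.

\begin{theorem}[Buff--Epstein \cite{BE}]\label{tm:BE}
The conjugacy classes of the maps of $\mathcal X$ are dense in the non-empty set
$\supp(\mu_\bif)$. For $g\in\mathcal X$, the linear forms $\tau_c$, $c\in\Cr$, are linearly
independent.
\end{theorem}

We fix $g\in\mathcal X$ and set $M=\max(2,\sup|g'|)$. By Ma\~n\'e's theorem \cite{Ma}, for
each $\ga>0$ the map $g$ is uniformly expanding on the compact invariant set
\[X_\ga=\{x\in\P^1:\ \dist(g^n(x),\Cr)\ge\ga\ \text{for all }n\ge0\}.\]

\begin{definition}
Let $\ga',\varrho>0$. A \emph{word} of length $N$ is a sequence $w=(x_0,\dots,x_N)$ in
$\P^1$ such that $\dist(g(x_j),x_{j+1})\le\varrho$ and $\dist(x_j,\Cr)\ge\ga'$ for $j<N$.
Its \emph{expansion} is $\Lambda(w)=\prod_{j<N}|g'(x_j)|$. Words which are infinite to the
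right or to the left are defined in the same way.
\end{definition}

Note that the last point of a word may be critical. Given $\ga'$, there are $\sigma>1$ and
$C>0$ such that, for all small $\varrho$, words of length $N$ satisfy
\begin{equation}\label{eq:exp}
\Lambda(w)\ge\sigma^N/C.
\end{equation}
Indeed, pick $n_0$ with $|(g^{n_0})'|>2$ on $X_{\ga'}$. By compactness there is $n_1\geq n_0$
such that, for small $\varrho$, the first $n_0$ steps of any word of length $n_1$ have
expansion at least $2$. Cut $w$ into blocks of length $n_0$, leaving fewer than $n_1$
factors at the end. These last factors are bounded below.

\begin{lemma}\label{lm:connect}
Let $\ga>0$ and let $Z$ be a compact set disjoint from $\Cr\cup\Po$. There is
$\ga'\in(0,\ga)$ with the following property. For every $\varrho>0$ there is $L$ such that,
for all $\xi\in X_\ga$ and $x\in Z$, some point $x'$ within $\varrho$ of $\xi$ satisfies
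$g^L(x')=x$ and $\dist(g^j(x'),\Cr)\ge\ga'$ for $0\le j\le L$.
\end{lemma}

\begin{proof}
By expansion, there is $\varrho_1>0$ such that the inverse branches of $g$ along the orbit
of any $\xi\in X_\ga$ are defined on $\D(g^n(\xi),\varrho_1)$. They shrink this disk at a
uniform exponential rate and keep it within $\ga/2$ of the orbit. There is $m$ such that
$g^m$ maps every disk of radius $\varrho_1$ onto $\P^1$. The compact set
$\bigcup_{0\le j\le m}g^{-j}(Z)$ misses $\Cr$. Let $\ga'\le\ga/2$ be smaller than its
distance to $\Cr$. For $n$ large, take $L=n+m$, and pull back along the orbit of $\xi$ a
point of $g^{-m}(x)\cap\D(g^n(\xi),\varrho_1)$.
\end{proof}

\subsection{Uniformly perfect sets meet $X_\ga$}

\begin{proposition}\label{prop:game}
For every $\eta\in(0,1)$ there is $\ga>0$ with the following property. Let $E\subset\P^1$ be
compact and non-empty and let $\delta>0$. Assume that $\dist(E,\Po)\le\delta/\eta$ and that,
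for all $\zeta\in E$ and $0<t\le\delta$, there is $\zeta'\in E$ with
$\eta t\le\dist(\zeta,\zeta')\le t$. Then $E\cap X_\ga\neq\varnothing$.
\end{proposition}

\begin{proof}
Choose $r_g$ so that the disks $\D(c,2r_g)$, $c\in\Cr$, are disjoint and miss $\Po$. Let $p$
be precritical, say $g^n(p)=c\in\Cr$ with $n\geq0$. The component $U_p$ of
$g^{-n}(\D(c,2r_g))$ containing $p$ misses $\Po$ and is mapped univalently by $g^n$. Put
$s(p)=\dist(p,\partial U_p)$. By Koebe's theorem, for $\ga\le r_g$ the part of $U_p$ sent to
$\D(c,\ga)$ lies in $\D(p,C\ga s(p))$, where $C$ depends only on $g$. With $\beta=\eta/8$,
it is thus enough to find $\zeta\in E$ such that
\begin{equation}\label{eq:bad}
\dist(\zeta,p)\ge\beta^2s(p)/4\quad\text{for every precritical point }p.
\end{equation}

Let $p\ne p'$ be precritical, of orders $n\le n'$. Then $g^{n'}(p)\in\Cr\cup\Po$, so
$p\notin U_{p'}$. Hence $\dist(p,p')\ge\min(s(p),s(p'))$.

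Put $\delta_i=\beta^i\delta$ and pick $\zeta_0\in E$ within $\delta/\eta$ of $\Po$. Suppose
that $\zeta_i\in E$ is chosen. At most one point $p$ with $s(p)>4\delta_i$ lies within
$2\delta_i$ of $\zeta_i$. By the assumption for $t=\delta_i/2$, we can pick
$\zeta_{i+1}\in E$, possibly equal to $\zeta_i$, within $\delta_i/2$ of $\zeta_i$ and at
distance at least $\eta\delta_i/4=2\delta_{i+1}$ from this point. The limit $\zeta\in E$
lies within $\delta_i$ of each $\zeta_i$. Therefore $\dist(\zeta,p)\ge\delta_{i+1}$ whenever
$s(p)>4\delta_i$.

If $s(p)\le4\delta/\eta$, the least $i\geq0$ with $s(p)>4\delta_i$ satisfies
$s(p)\le4\delta_i/\beta$, and \eqref{eq:bad} follows. If $s(p)>4\delta/\eta$, then
$\dist(\zeta,\Po)\le2\delta/\eta<s(p)/2$, while $\dist(p,\Po)\ge s(p)$. So \eqref{eq:bad}
holds again.
\end{proof}

\section{A skew product and its perturbations}\label{sec:skew}

\subsection{The skew product}\label{sec:F0}
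We use the sup norm on $\C^{k-1}$. We put $\mathbf e=(1,0,\dots,0)$ and denote by $\hat y$
the first coordinate of $y$. Fix a lift $G$ of $g$, and two critical points $c_1,c_2$ with
distinct critical values $v_1,v_2$.

For $a=1,2$, pick two distinct preimages $x_{a,0},x_{a,1}$ of $c_a$, with lifts satisfying
$G(z_{a,0})=G(z_{a,1})$. Choose a form $H$ of degree $d$ on $\C^2$ such that
$H(z_{a,0})\ne H(z_{a,1})$ for $a=1,2$, and $|H|\le\|G\|/8$. Let $D_a$ be a closed disk
around $c_a$, disjoint from $\Po$. We take it so small that, for all $x\in D_a$, the two
preimages $[z]$ of $x$ near $x_{a,0}$ and $x_{a,1}$ give distinct points
$[G(z):H(z)\mathbf e]$.

The iterated preimages of any point become dense in $\P^1$, and the pullbacks of $D_a$
shrink uniformly. So for some $s\ge1$ there are inverse branches $\psi_{a,0},\psi_{a,1}$ of
$g^s$ which map $D_a$ into its interior and satisfy $g^{s-1}(\psi_{a,m}(c_a))=x_{a,m}$. The
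compact set
\[K=\bigcup_{a,m}\ \bigcup_{0\le j<s}g^j(\psi_{a,m}(D_a))\]
is disjoint from $\Cr\cup\Po$. A sequence $\om=(\om_1,\om_2,\dots)$ of symbols $0,1$ defines
a backward orbit $(x_{-n})_{n\ge0}$ of $x_0=c_a$ by
$x_{-js}=\psi_{a,\om_j}(x_{-(j-1)s})$. We call it a \emph{history} of $c_a$. It lies in $K$
for $n\ge1$. We also fix a periodic point $o\notin K\cup\Po$, with cycle $O$, and a form $S$
of degree $d-1$ whose zeros lie in $\Po$.

For a small $\ka>0$, we define an endomorphism of $\P^k$ by
\[F_0[z:y]=\big[G(z):(H(z)+\ka S(z)\hat y)\,\mathbf e+\ka^2y^{[d]}\big].\]
Let $\mathcal E$ be the vector space of $(k+1)$-tuples of forms of degree $d$ in $(z,y)$,
with a fixed norm. For small $\la\in\mathcal E$, we get an endomorphism $F_\la$ by adding
$\la$ to the tuple above. The map $\la\mapsto F_\la\in\End_d(\P^k)$ is open.

For $x\in\P^1$ choose a unitary matrix $Q_x$ with $[Q_x(1,0)]=x$. The \emph{chart of $x$} is
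$(u,y)\mapsto[Q_x(1,u):y]$. We call $u$ the \emph{abscissa} and $y$ the \emph{height}. If
$x'$ is close to $g(x)$, then $F_\la$ reads
\[(u,y)\longmapsto(U(\la;u,y),Y(\la;u,y))\]
from the chart of $x$ to the chart of $x'$. This holds for $|y|\le3$ and small $u,\la$, with
bounds independent of $x,x'$. At $\la=0$, the function $U$ does not depend on $y$, and
\begin{equation}\label{eq:chart}
\begin{aligned}
|\partial_uU|&=|g'(x)|+O\big(|u|+\dist(g(x),x')\big),\\
Y&=\big((H(z)+\ka S(z)\hat y)\,\mathbf e+\ka^2y^{[d]}\big)/\chi(u),
\end{aligned}
\end{equation}
where $z=Q_x(1,u)$ and $\|G(z)\|/2\le|\chi(u)|\le\|G(z)\|$. Thus, for small $\ka$ and then
small $\la$,
\begin{equation}\label{eq:contract}
|Y|\le\tfrac12,\qquad\|\partial_yY\|\le\vartheta/2,\qquad\text{where }
\vartheta:=C_0\ka\le M^{-320}.
\end{equation}
The constant $C_0$, the constant $c_0$ below, and those implied in $O(\ka)$ and $O(\ka^2)$
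depend only on the data chosen before $\ka$. We fix $\ka$ small in terms of these data.

\subsection{Orbits which follow a word}
Let $0<\ga\le\dist(\Cr,\Po\cup O)$. Its value will be fixed in Section~\ref{sec:tangency}.
Let $\ga'$ be given by Lemma~\ref{lm:connect} for $Z=K\cup O$. We choose $r_0$ small, then
$r\ll r_0$, and then $\varrho,\eps_0\ll r$. In particular, we ask that
\begin{equation}\label{eq:r0}
3r_0<\ga',\qquad 3r_0<\dist(o,K),
\end{equation}
and that two $g$-orbits in $X_\ga$ which stay $4r_0$-close for all times coincide. From now
on, $C$ denotes constants which may depend on $\ga$ and on these choices, but not on the
words or on $\la$.

An orbit of $F_\la$ \emph{follows} the word $(x_j)$ if its $j$-th point has coordinates
$(u_j,y_j)$ with $|u_j|\le r_0$ and $|y_j|<3$ in the chart of $x_j$. Given two such orbits,
we write $\Delta u_j,\Delta y_j$ for the differences of their coordinates.

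\begin{lemma}\label{lm:cross}
Let $w$ be a word of length $N\ge1$ and let $|\la|<\eps_0$.
\begin{enumerate}
\item For $|y|<3$ and $|u|<r$, exactly one orbit follows $w$ with $y_0=y$ and $u_N=u$. Its
coordinates $A_w(\la;y,u):=u_0$ and $B_w(\la;y,u):=y_N$ are holomorphic.
\item If two orbits follow $w$ and $\Delta u_N=0$, then $|\Delta u_j|\le C|\la||\Delta y_j|$
and $|\Delta y_j|\le\vartheta^j|\Delta y_0|$.
\item If two orbits follow $w$ and $\Delta y_0=0$, then
$|\Delta u_j|+|\Delta y_j|\le C|\Delta u_N|$ and
\[C^{-1}\Lambda(w)^{-1.1}|\Delta u_N|\le|\Delta u_0|\le C\Lambda(w)^{-0.9}|\Delta u_N|.\]
\end{enumerate}
Here $C$ does not depend on $r_0,r,\varrho,\eps_0$.
\end{lemma}

\begin{proof}
Let $m_j=\max_{i\le j}\sigma^{j-i}/\Lambda(x_i,\dots,x_j)$. By \eqref{eq:exp} we have
$1\le m_j\le C$, and $m_{j+1}|g'(x_j)|\ge\sigma m_j$. By \eqref{eq:chart} and
\eqref{eq:contract},
\begin{equation}\label{eq:diff}
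|\Delta u_{j+1}-\alpha_j\Delta u_j|\le C|\la||\Delta y_j|,\qquad
|\Delta y_{j+1}|\le C|\Delta u_j|+\tfrac\vartheta2|\Delta y_j|,
\end{equation}
where $|\alpha_j|/|g'(x_j)|$ is uniformly close to $1$ for small $r_0$. In particular
$m_{j+1}|\alpha_j|\ge\sqrt\sigma\,m_j$.

For the existence in (1), solve the equation $U(\la;u_j,y_j)=u_{j+1}$ of the $j$-th step as
$u_j=\Psi_j(u_{j+1},y_j)$. Orbits are the fixed points of the operator which replaces $u_j$
by $\Psi_j(u_{j+1},y_j)$ and $y_{j+1}$ by $Y(\la;u_j,y_j)$, for $0\le j<N$. We have
\[m_j|\Psi_j(u_{j+1},y_j)|\le\sigma^{-1/2}m_{j+1}|u_{j+1}|+C(\varrho+|\la|).\]
So the operator preserves the set where $m_j|u_j|\le r_0$ and $|y_{j+1}|\le1$. It contracts
the norm $\max_j\max(m_j|u_j|,t|y_j|)$ if $t$ is small and $\eps_0\ll t$. Its fixed point
depends holomorphically on $(\la,y,u)$.

If $\Delta u_N=0$, a descending induction based on \eqref{eq:diff} gives
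$m_j|\Delta u_j|\le C'|\la||\Delta y_j|$ for a suitable constant $C'$. Then
$|\Delta y_{j+1}|\le\vartheta|\Delta y_j|$. This proves (2), and the uniqueness in (1).

If $\Delta y_0=0$, an ascending induction shows that $m_j|\Delta u_j|$ is non-decreasing and
that $|\Delta y_j|\le C'm_j|\Delta u_j|$. Hence
$|\Delta u_{j+1}|=e^{\iota_j}|g'(x_j)||\Delta u_j|$ with $|\iota_j|\le\frac1{10}\log\sigma$.
Together with \eqref{eq:exp}, this gives (3).
\end{proof}

\subsection{Strands}
For a finite word $w$, we put $b_w(\la;u)=B_w(\la;0,u)$. Let $\om$ be a history of $c_a$. By
Lemma~\ref{lm:cross}, for $|u|<r$ there is a unique backward orbit which follows $\om$ and
ends at the abscissa $u$. Let $b_\om(\la;u)$ be its final height. The graph of
$b_\om(\la;\cdot)$ is the \emph{strand} of $\om$. If the last $\ell$ steps of $w$ are those
of $\om$, then
\begin{equation}\label{eq:suffix}
|B_w(\la;y,u)-b_\om(\la;u)|\le6\vartheta^\ell.
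\end{equation}
We denote by $\om[j]$ the sequence obtained from $\om$ by changing the symbol $\om_{j+1}$.

\begin{lemma}\label{lm:strands}
There are $c_0,\eta_1>0$, independent of $\ga$, with the following properties.
\begin{enumerate}
\item If two histories $\om,\om'$ of $c_a$ first differ at the symbol of index $j+1$, then
$\Delta b=b_{\om'}-b_\om$ satisfies everywhere
\[c_0(c_0\ka)^{js}\le|\Delta\hat b|=|\Delta b|\le\vartheta^{js}.\]
\item For $|\la|\le\eps_0/2$ and $|u|\le r/2$, we have
$|b_{\om[j+1]}-b_\om|\ge\eta_1|b_{\om[j]}-b_\om|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two histories merge at the time $-js$, at a point of $D_a$. By \eqref{eq:chart} and the
choice of $H$ and $D_a$, the heights at this time satisfy
$c_0\le|\Delta\hat y|=|\Delta y|\le1$. At later times, Lemma~\ref{lm:cross}(2) and
\eqref{eq:chart} give, for small $r_0$ and $\eps_0$,
\[\Delta y_{n+1}=\ka\,\beta_n\,\Delta\hat y_n\,\mathbf e+O(\ka^2)|\Delta y_n|.\]
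Here $|\beta_n|\ge2c_0$, because $S$ does not vanish on $K$. So the first coordinate remains
the largest one, and (1) follows.

We first prove (2) at $(\la,u)=(0,0)$. There all abscissas vanish and all heights lie in
$\C\mathbf e$. At the time $-js$, the height for $\om$ is within $1$ of the height for
$\om[j]$, and at distance at least $c_0(c_0\ka)^s$ from the height for $\om[j+1]$. These
three heights have modulus at most $1/2$. They then undergo the same composition of maps of
the form \eqref{eq:chart}, each of which is univalent on $\D(0,3)$ and sends this disk into
itself. By Koebe's theorem, the quotient
\[(\hat b_{\om[j]}-\hat b_\om)/(\hat b_{\om[j+1]}-\hat b_\om)\]
is bounded at $(0,0)$, independently of $j$, $\om$ and $\ga$. By (1), it is a holomorphic
function of $(\la,u)$ which omits $0$ and $1$. Schottky's theorem, applied on the complex
lines through the origin, gives (2).
\end{proof}

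Since $\vartheta^2\le c_0\ka$, item (1) also gives
\begin{equation}\label{eq:square}
(\sup|\Delta b|)^2\le c_0^{-1}\inf|\Delta b|.
\end{equation}

\subsection{Leaves}
We identify points near $v_a$ with their abscissas in the chart of $v_a$. If $\xi\in X_\ga$
and $|\xi|\le\varrho/M$, then $(v_a,g(\xi),g^2(\xi),\dots)$ is a word, called the \emph{word
of $\xi$}. By Lemma~\ref{lm:cross}, for $|y|<3$ exactly one orbit with initial height $y$
follows it. Let $\varphi_\xi(\la;y)$ be its initial abscissa. The graph of
$\varphi_\xi(\la;\cdot)$ is the \emph{stable leaf} of $\xi$. If a finite word $w$ and the
word of $\xi$ have a common initial segment $w'$, then
\begin{equation}\label{eq:prefix}
|A_w(\la;y,u)-\varphi_\xi(\la;y)|\le C\Lambda(w')^{-0.9}.
\end{equation}
We have $\varphi_\xi(0;y)=\xi$, and distinct leaves are disjoint by the choice of $r_0$. So
the leaves form a holomorphic motion parametrized by $(\la,y)$. We add to it the two
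motionless points $1$ and $\infty$, and we fill in its gaps.

\begin{theorem}[Bers--Royden \cite{BR}, see \cite{Mi} for several parameters]
Consider a holomorphic motion of a closed subset of $\P^1$ with at least three points,
parametrized by the unit ball of a finite-dimensional complex normed space and based at $0$.
Over the ball of radius $1/3$, it has a unique extension to a holomorphic motion of $\P^1$
whose Beltrami coefficients are harmonic off the given set.
\end{theorem}

We obtain functions $\varphi_\zeta(\la;y)$ with disjoint graphs, for all $\zeta\in\C$,
$|\la|<\eps_0/3$ and $|y|<1$. Uniqueness on the subspace $\{\la=0\}$ shows that
$\varphi_\zeta(0;y)=\zeta$. Fix $\eps_1\le\eps_0/100$. Harnack's inequality for the function
$\la\mapsto\log(C/|\varphi_\zeta-\varphi_{\zeta'}|)$ on $\{|\la|<\eps_0/4\}$ gives
\begin{equation}\label{eq:holder}
C^{-1}|\zeta-\zeta'|^{1.1}\le|\varphi_\zeta-\varphi_{\zeta'}|\le C|\zeta-\zeta'|^{0.9}
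\end{equation}
for $|\zeta|,|\zeta'|\le1$, $|\la|<\eps_1$ and $|y|\le3/4$. On the same set, the Schwarz
lemma then yields
\begin{equation}\label{eq:schwarz}
|\varphi_\zeta-\varphi_{\zeta'}-(\zeta-\zeta')|\le C|\la||\zeta-\zeta'|^{0.9}.
\end{equation}

\section{Transversality for a Cantor set of critical points}\label{sec:LS}

From now on, $(U,Y)$ denotes $F_\la$ read from the chart of $c_a$ to the chart of $v_a$. The
function $g_a(u):=U(0;u,y)$ has a zero of order exactly two at $u=0$.

\subsection{Six independent directions}
For $|y|<3$, let $(0,y_n)$ be the coordinates of $F_0^n(0,y)$ in the chart of $g^n(c_a)$.
Let $U_n$ be the first component of $F_\la$ read from this chart to the next one. Put
$\alpha_n=\partial_uU_n(0;0,0)$, and let $\dot U_n(\la;y)$ be the part of $U_n(\la;0,y)$
which is linear in $\la$. We define linear forms on $\mathcal E$ by
\[\rho_a(\la;y)=\sum_{n\ge0}\frac{\dot U_n(\la;y_n)}{\alpha_1\cdots\alpha_n}.\]
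The series converges geometrically, uniformly in $\ka$, and it does not involve $\ga$.

The map $F_\la$ sends the leaf of $g^n(c_a)$ into the leaf of $g^{n+1}(c_a)$ for $n\geq1$,
and at $\la=0$ all these leaves are given by $u=0$. Differentiating these inclusions at
$\la=0$ and summing, we find that $\rho_a(\la;y)$ is the linear part in $\la$ of
$\Theta_0(\la;0,y)$, where
\[\Theta_\zeta(\la;u,y):=U(\la;u,y)-\varphi_\zeta(\la;Y(\la;u,y)).\]
With \eqref{eq:schwarz}, we get for $|\la|<\eps_1$, $|u|\le r/2$, $|y|<3$ and $|\zeta|\le1$,
\begin{equation}\label{eq:Theta}
\big|\Theta_\zeta(\la;u,y)-g_a(u)+\zeta-\rho_a(\la;y)\big|
\le C|\la|\big(|\la|+|u|+|\zeta|^{0.9}\big).
\end{equation}

\begin{lemma}\label{lm:six}
There are $\la_{a,m}\in\mathcal E$, for $a\in\{1,2\}$ and $m\in\{0,1,2\}$, which do not
depend on $\ka$ and satisfy
$\rho_{a'}(\la_{a,m};y)=\delta_{aa'}\,\hat y^m+O(\ka)$ for $|y|<3$.
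\end{lemma}

\begin{proof}
We use perturbations which add $\hat y^mG_m(z)$ to $G(z)$, where $G_m$ is a pair of forms of
degree $d-m$. For $m=0$, the perturbed map is a skew product over a perturbation of $g$, and
the leaf of $v_a$ is the fiber over the continuation of this preperiodic point. So
$\rho_a(\la;y)=\tau_{c_a}(G_0)$ for all $y$, and Theorem~\ref{tm:BE} provides $\la_{1,0}$
and $\la_{2,0}$.

For $m=1,2$, the term $n=0$ of $\rho_a$ is a constant multiple of $\hat y^m$. The constant
vanishes exactly when $G_m$ is proportional to $G$ at $c_a$. Let $G_m$ be a constant vector
representing $v_{3-a}$, multiplied by a form which does not vanish at $c_a$. Since
$v_1\ne v_2$, after scaling the term $n=0$ of $\rho_{a'}$ equals $\delta_{aa'}\hat y^m$. For
$n\ge1$, by \eqref{eq:chart}, the height $y_n$ is within $O(\ka)$ of a vector which depends
neither on $y$ nor on $\ka$. The remaining terms therefore add up to a constant plus
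$O(\ka)$. We remove the two constants by subtracting a combination of $\la_{1,0}$ and
$\la_{2,0}$.
\end{proof}

Let $V$ be the span of these six vectors. Choose three distinct histories of $c_1$ and three
distinct histories of $c_2$. We call them $\om^i$, $i\in\Z/6\Z$, where $\om^i$ is a history
of $c_{a(i)}$. The heights $y^i=b_{\om^i}(0;0)\in\C\mathbf e$ depend only on $F_0$. By
Lemma~\ref{lm:strands}, the three heights over each $c_a$ are distinct. We claim that
\[T:V\longrightarrow\C^6,\qquad T(\la)=\big(\rho_{a(i)}(\la;y^i)\big)_i,\]
is invertible. Indeed, replace the three values of each $\rho_a(\la;\cdot)$ by its divided
differences of orders $0,1,2$. By the Cauchy formula, divided differences at points of
$\overline\D(0,1/2)$ are bounded by a universal multiple of the supremum on $\D(0,3)$. By
Lemma~\ref{lm:six}, the resulting matrix is within $O(\ka)$ of a unitriangular matrix with
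bounded entries. This proves the claim.

We give $\C^6$ the sup norm and put $C_1=2\|T^{-1}\|$. Fix $j_0\geq 1$ such that, for all $i$,
\begin{equation}\label{eq:j0}
\|\rho_{a(i)}(\cdot\,;y)-\rho_{a(i)}(\cdot\,;y^i)\|\le\frac1{2C_1}
\quad\text{when }|y-y^i|\le6\vartheta^{j_0s}.
\end{equation}
A history of $c_{a(i)}$, or its strand, has \emph{type $i$} if its first $j_0$ symbols are
those of $\om^i$.

Let $\la_*=\la_{1,1}+\la_{2,1}$ and $\U_\eps=\{\la\in\mathcal E:|\la-\eps\la_*|<\mu\eps\}$.
By Lemma~\ref{lm:six}, we can fix $\mu>0$ such that
\begin{equation}\label{eq:U}
|\rho_a(\la;y)-\eps\hat y|\le\eps/50\qquad\text{for }\la\in\U_\eps,\ |y|<3.
\end{equation}
None of $C_1,j_0,\mu$ depends on $\ga$. The number $\eps$ is chosen after all the other
constants, and the constants $C$ do not depend on it.

\subsection{Critical values and passages}
Consider the holomorphic functions $\Phi$ on $\D(0,r)$ such that $\Phi-g_a$ is uniformly
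close enough to a constant. They form a convex set. Each of them has a unique critical point
$p(\Phi)$ in $\D(0,r/2)$. This point is non-degenerate, lies in $\D(0,r/4)$, and is a
Lipschitz function of $\Phi$. Put $\cv(\Phi)=\Phi(p(\Phi))$. Along the segment
$\Phi_t=(1-t)\Phi+t\tilde\Phi$, the derivative of $\cv(\Phi_t)$ is
$(\tilde\Phi-\Phi)(p(\Phi_t))$. Hence $\cv$ is $1$-Lipschitz for the sup norm, and
\begin{equation}\label{eq:cv}
\big|\cv(\tilde\Phi)-\cv(\Phi)-(\tilde\Phi-\Phi)(p(\Phi))\big|\le C\|\tilde\Phi-\Phi\|^2.
\end{equation}

\begin{definition}
A \emph{passage of type $i$} is a pair of words $(w^-,w^+)$ as follows. The word $w^-$ is
finite, and its last $j_0s$ steps are those of $\om^i$. For some $\xi\in X_\ga$ with
$|\xi|\le\eps$ in the chart of $v_{a(i)}$, the word $w^+$ is either the word of $\xi$, or a
finite word which shares with it an initial segment of expansion at least $1/\eps$. We put
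\[\Phi(\la;u,u')=U(\la;u,b_{w^-}(\la;u))-A_{w^+}\big(\la;Y(\la;u,b_{w^-}(\la;u)),u'\big),\]
where $A_{w^+}=\varphi_\xi$ if $w^+$ is infinite. We denote by $\Gamma(\la;u')$ the critical
point of $\Phi(\la;\cdot,u')$, and by $R(\la;u')$ its critical value.
\end{definition}

At $\la=0$, neither $A_{w^+}$ nor $\varphi_\zeta$ depends on $y$. By the Schwarz lemma,
$\Phi(\la;\cdot,u')-g_a$ is within $C|\la|$ of a constant. The same is true of
$\Theta_\zeta(\la;\cdot,\cdot)-g_a$. We reduce $\eps_1$ so that the discussion above applies
to all these functions. Then $\Gamma$ and $R$ are holomorphic on
$\{|\la|<\eps_1\}\times\D(0,r)$, with $|\Gamma|<r/4$ and $|R|\le C$.

\begin{proof}[Proof of Theorem~\ref{tm:LS}]
Consider one of the passages, of type $i$, and let $f(\la)=R(\la;p(\la))$. Let $f^\flat$ be
the function obtained when $w^+$ is replaced by the word of $v_{a(i)}$. By \eqref{eq:prefix}
and \eqref{eq:holder}, we have $|f-f^\flat|\le C\eps^{0.9}$ on $\{|\la|<\eps_1\}$.

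Now $f^\flat(\la)$ is the critical value of $u\mapsto\Theta_0(\la;u,b_{w^-}(\la;u))$, and
the critical point has modulus at most $C|\la|$. By \eqref{eq:Theta}, the differential of
$f^\flat$ at $0$ is $\rho_{a(i)}(\cdot\,;b_{w^-}(0;0))$. The Cauchy estimates, together with
\eqref{eq:suffix} and \eqref{eq:j0}, give for small $\eps$
\[\|Df-\rho_{a(i)}(\cdot\,;y^i)\|\le\frac1{2C_1}+C\eps^{0.9}\le\frac1{C_1}\]
at all points within $C_1\eps$ of $\U_\eps$.

For $\nu\in V$, let $\mathbf f(\nu)\in\C^6$ have $i$-th coordinate $f(\la+\nu)$ if there is a
passage of type $i$, and $\rho_{a(i)}(\nu;y^i)$ otherwise. The map
$\nu\mapsto\nu-T^{-1}\mathbf f(\nu)$ is $\frac12$-Lipschitz on the closed ball of radius
$C_1\delta$ in $V$, and it moves the origin by at most $C_1\delta/2$. So it has a fixed point
$\nu$ in this ball, and $\la'=\la+\nu$ is the required parameter.
\end{proof}

\section{Tangencies at every parameter}\label{sec:tangency}

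Fix $\la\in\U_\eps$ and a type $i$, and let $a=a(i)$. For a history $\om$ of type $i$ and
$|\zeta|\le\eps$, we put
\[\Phi_{\om,\zeta}(u)=\Theta_\zeta(\la;u,b_\om(\la;u)),\qquad
R_{\om,\zeta}=\cv(\Phi_{\om,\zeta}).\]
Theorem~\ref{tm:tangency} asserts that $R_{\om,\xi}=0$ for some $\om$ and some
$\xi\in X_\ga$ with $|\xi|\le\eps$. Since $R_{\om,\zeta}$ is continuous in $(\om,\zeta)$,
the set
\[E=\{\zeta\in\overline\D(0,\eps):\ R_{\om,\zeta}=0\text{ for some }\om\text{ of type }i\}\]
is compact. We will check that it satisfies the assumptions of
Proposition~\ref{prop:game}.

The critical point $p$ of $\Phi_{\om,\zeta}$ satisfies $|p|\le C\eps$. By \eqref{eq:Theta}
and \eqref{eq:U}, for small $\eps$ we have
\begin{equation}\label{eq:linear}
|\Theta_\zeta(\la;p,y)+\zeta-\eps\hat y|\le\eps/25\qquad\text{for }|y|<3.
\end{equation}
In particular, $\zeta\mapsto\zeta+R_{\om,\zeta}$ maps $\overline\D(0,\eps)$ into itself. By
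Brouwer's theorem, for every $\om$ there is $\zeta$ with $R_{\om,\zeta}=0$.

\begin{lemma}\label{lm:compare}
Let $\eps$ be small enough. Assume that $\om\ne\om'$ and $R_{\om,\zeta}=R_{\om',\zeta'}=0$.
Let $p=p(\Phi_{\om,\zeta})$ and $y_*=Y(\la;p,b_\om(\la;p))$. Then
\[\frac12\le\frac{|\varphi_{\zeta'}(\la;y_*)-\varphi_\zeta(\la;y_*)|}
{\eps\,|b_{\om'}(\la;p)-b_\om(\la;p)|}\le2.\]
\end{lemma}

\begin{proof}
We drop $\la$ from the notation and put $\Delta b=b_{\om'}-b_\om$ and
\begin{gather*}
I=\Theta_\zeta(p,b_{\om'}(p))-\Theta_\zeta(p,b_\om(p)),\qquad
J=\varphi_{\zeta'}(y_*)-\varphi_\zeta(y_*),\\
h=\eps\sup|\Delta b|+|\zeta-\zeta'|^{0.9}.
\end{gather*}
By \eqref{eq:linear}, the Cauchy estimates and Lemma~\ref{lm:strands}(1), the ratio
$|I|/(\eps|\Delta b(p)|)$ lies between $0.9$ and $1.1$.

For $|y|\le1/2$, the function $\Theta_\zeta$ is $C\eps$-Lipschitz in $y$. With
\eqref{eq:holder}, this gives $\|\Phi_{\om',\zeta'}-\Phi_{\om,\zeta}\|\le Ch$. By
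\eqref{eq:schwarz}, the function $\varphi_{\zeta'}-\varphi_\zeta$ is
$C\eps|\zeta-\zeta'|^{0.9}$-Lipschitz for $|y|\le1/2$. So the value of
$\Phi_{\om',\zeta'}-\Phi_{\om,\zeta}$ at $p$ is within $Ch^2$ of $I-J$. Both critical values
vanish, so \eqref{eq:cv} gives $|I-J|\le Ch^2$. Finally, \eqref{eq:square} and the lower
bound in \eqref{eq:holder} show that
\[h^2\le2\eps^2(\sup|\Delta b|)^2+2|\zeta-\zeta'|^{1.8}\le C\eps|I|+C\eps^{0.7}|J|.\]
Thus $J/I$ is close to $1$ when $\eps$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:tangency}]
Let $\zeta\in E$, with $R_{\om,\zeta}=0$, and let $p,y_*$ be as in Lemma~\ref{lm:compare}.
For $j\ge j_0$, the history $\om[j]$ has type $i$. Pick $\zeta_j\in E$ with
$R_{\om[j],\zeta_j}=0$, and put
\[J_j(\la')=\varphi_{\zeta_j}(\la';y_*)-\varphi_\zeta(\la';y_*).\]
By Lemmas~\ref{lm:strands} and~\ref{lm:compare}, the numbers $J_j(\la)$ are non-zero and
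tend to $0$. Moreover,
\[|J_j(\la)/J_{j+1}(\la)|\le4/\eta_1,\qquad|J_{j_0}(\la)|\ge\tfrac12c_0(c_0\ka)^{j_0s}\eps.\]
So $\zeta_j\ne\zeta$, and $\zeta_j\to\zeta$ by \eqref{eq:holder}.

If $\zeta_j\ne\zeta_{j+1}$, the holomorphic function $J_j/J_{j+1}$ omits $0$ and $1$ on
$\{|\la'|<\eps_0/3\}$. By Schottky's theorem, its value at $0$ is bounded in terms of
$\eta_1$ alone. This value is $(\zeta_j-\zeta)/(\zeta_{j+1}-\zeta)$. Also, by
\eqref{eq:schwarz}, the number $J_{j_0}(\la)$ is within $C\eps^{1.9}$ of
$\zeta_{j_0}-\zeta$. Hence there is $\eta_2\in(0,1)$, \emph{independent of $\ga$}, such that
for small $\eps$
\[|\zeta_{j_0}-\zeta|\ge\eta_2\eps,\qquad|\zeta_{j+1}-\zeta|\ge\eta_2|\zeta_j-\zeta|
\quad(j\ge j_0).\]
Given $0<t\le\eta_2\eps$, the first $j\geq j_0$ with $|\zeta_j-\zeta|\le t$ satisfies
$|\zeta_j-\zeta|\ge\eta_2t$. Furthermore, $E$ lies within $\eps$ of $v_a\in\Po$, where the
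Euclidean and spherical distances nearly agree. So $E$ satisfies the assumptions of
Proposition~\ref{prop:game} with $\eta=\eta_2/2$ and $\delta=\eta_2\eps$.

This holds for every $\ga$, provided that $\eps$ is small in terms of $\ga$, and $\eta$ does
not depend on $\ga$. We may therefore take $\ga$ at most equal to the value given by
Proposition~\ref{prop:game} for this $\eta$. Then $E\cap X_\ga\ne\varnothing$.
\end{proof}

\section{Chains of critical relations}\label{sec:chains}

We now fix $\ga$ and $\eps$ so that Theorems~\ref{tm:LS} and~\ref{tm:tangency} hold.

\subsection{A toy model}
This paragraph only explains the exponents, and is not used in the proofs. Suppose that the
transition from the $n$-th fold to the next one is $u\mapsto e^{t_n}(u^2+R_n)$, where
$t_{n+1}=\frac32t_n$. If $|R_n|\le e^{-5t_n}$, it maps the disk of radius $e^{-5t_n/2}$ into
the disk of radius $e^{-5t_{n+1}/2}$. The choice of an itinerary only gives
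$|R_n|\approx e^{-t_n}$, so the parameter has to move by this amount. Six independent
relations allow us to keep $R_n=0$ until the moves have size about
$e^{-t_{n+5}}\le e^{-7t_n}$, which is harmless.

\subsection{Joining a leaf to a strand}

\begin{lemma}\label{lm:join}
Let $\xi\in X_\ga$ with $|\xi|\le\eps$ in the chart of $v_1$ or $v_2$, and let $\om$ be a
history of $c_1$ or $c_2$. Let $t\ge1$ and $\ell=\lceil t/(40\log M)\rceil$. There is a word
$w=w(\xi,\om,t)$ of length at most $Ct$ which shares with the word of $\xi$ an initial
segment of expansion at least $e^t$, runs along the cycle $O$ for $\ell$ steps, and ends with
the last $\ell$ steps of $\om$. It satisfies
\begin{gather}
|A_w-\varphi_\xi|\le Ce^{-0.9t},\qquad|B_w-b_\om|\le6e^{-8t},\label{eq:join1}\\
|A_w(\la;y,u)-A_w(\la;y,u')|\ge C^{-1}e^{-1.2t}|u-u'|.\label{eq:join2}
\end{gather}
\end{lemma}

\begin{proof}
Follow the word of $\xi$ until the expansion first reaches $e^t$. This takes at most $Ct$
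steps by \eqref{eq:exp}, and the expansion is then at most $Me^t$. Use
Lemma~\ref{lm:connect} to reach $o$ in $L+1$ steps, and run along $O$ for $\ell$ steps. Use
the lemma again to reach the point $x_{-\ell}\in K$ of $\om$, and follow $\om$ to its end.
Then $\Lambda(w)\le Ce^tM^{2\ell}\le Ce^{1.05t}$, and $\vartheta^\ell\le e^{-8t}$ by
\eqref{eq:contract}. The estimates follow from \eqref{eq:prefix}, \eqref{eq:suffix} and
Lemma~\ref{lm:cross}(3).
\end{proof}

For a word $w$ ending at $c_a$ and $|p|\le r/4$, we define in the chart of $c_a$ the open set
\[\mathcal B(w,p,t)=\big\{(u,y):\ |u-p|<e^{-5t/2},\ |y-b_w(\la;u)|<e^{-5t}\big\}.\]

\begin{lemma}\label{lm:box}
Let $t$ be large enough. Let $(w^-,w)$ be a passage, where $w=w(\xi,\om,t)$ has length $N$.
Let $\la\in\U_\eps$ and $|p|,|p'|\le r/4$, and assume that
\[p=\Gamma(\la;p'),\qquad|R(\la;p')|\le e^{-5t}.\]
Put $\mathcal B=\mathcal B(w^-,p,t)$. Then the orbits of the points of $F_\la(\mathcal B)$
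follow $w$, and
\[F_\la^{N+1}(\mathcal B)\subset\mathcal B(w,p',3t/2).\]
Moreover, $F_\la^j(\mathcal B)$ has diameter at most $Ce^{-5t/2}$ for $0\le j\le N+1$.
\end{lemma}

\begin{proof}
Let $(u,y)\in\mathcal B$, with image $(U,Y)$, and consider $f(u')=U-A_w(\la;Y,u')$. Since $p$
is the critical point of $\Phi(\la;\cdot,p')$,
\[|f(p')|\le|R(\la;p')|+C|u-p|^2+C|y-b_{w^-}(\la;u)|\le Ce^{-5t}.\]
On the circle $|u'-p'|=e^{-3.75t}$, inequality \eqref{eq:join2} gives
$|f(u')-f(p')|\ge C^{-1}e^{-4.95t}$. By Rouch\'e's theorem, $f$ has a zero $u'$ inside this
circle. This means that the orbit of $(U,Y)$ follows $w$ and ends at
$(u',B_w(\la;Y,u'))$. By \eqref{eq:join1}, the last height is within
$12e^{-8t}<e^{-7.5t}$ of $b_w(\la;u')$. This proves the inclusion.

For two points of $\mathcal B$, the initial heights $Y$ and the final abscissas $u'$ differ
by at most $Ce^{-5t/2}$. We change these two data one at a time and apply
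Lemma~\ref{lm:cross}(2) and (3). This bounds the diameters.
\end{proof}

\subsection{Choosing the parameter}

\begin{proposition}\label{prop:chain}
Let $\la_0\in\U_\eps$, let $t_0$ be large enough and put $t_n=(3/2)^nt_0$. There are
$\la\in\U_\eps$ with $|\la-\la_0|\le Ce^{-0.9t_0}$, words $w_n=w(\xi_n,\om_{n+1},t_n)$ for
$n\ge0$, and points $p_n\in\overline\D(0,r/4)$ for $n\ge1$, with the following property. For
every $n\ge1$, the pair $(w_{n-1},w_n)$ is a passage, and its functions satisfy
\[p_n=\Gamma_n(\la;p_{n+1}),\qquad|R_n(\la;p_{n+1})|\le e^{-5t_n}.\]
\end{proposition}

In this statement and its proof, each $\om_n$ denotes a whole history.

\begin{proof}
Put $\delta_n=e^{-0.9t_n}$. The constants $C$ below depend neither on $n$ nor on $t_0$.

\emph{The data at stage $n$.} They consist of a parameter $\la_n\in\U_\eps$, finite words
$w_0,\dots,w_{n-1}$ and a point $\xi_n$. If we use the word of $\xi_n$ in place of $w_n$, the
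pairs $(w_{j-1},w_j)$ are passages of type $j \bmod 6$, for $1\le j\le n$. We define
holomorphic functions on $\{|\la|<\eps_1\}$ by descending induction on $j$:
\[p^n_{n+1}=0,\qquad p^n_j(\la)=\Gamma_j(\la;p^n_{j+1}(\la)),\qquad
f^n_j(\la)=R_j(\la;p^n_{j+1}(\la)).\]
They are uniformly bounded, hence uniformly Lipschitz on $\U_\eps$. We require that
\begin{equation}\label{eq:exact}
f^n_j(\la_n)=0\qquad\text{for }\max(1,n-5)\le j\le n.
\end{equation}
At stage $0$ we take $\xi_0=v_1$, and there is no condition.

\emph{From stage $n$ to stage $n+1$.} Apply Theorem~\ref{tm:tangency} at $\la_n$, with the
type $n+1$. It gives $\om_{n+1}$ and $\xi_{n+1}$ such that $R_{\om_{n+1},\xi_{n+1}}=0$ at
this parameter. Let $w_n=w(\xi_n,\om_{n+1},t_n)$. For large $t_0$, the pairs which contain
$w_n$ are passages of the required types. The second estimate in \eqref{eq:join1} gives
$|f^{n+1}_{n+1}(\la_n)|\le C\delta_n$.

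In the $n$-th passage, $\varphi_{\xi_n}$ has been replaced by $A_{w_n}$. By
\eqref{eq:join1}, this changes $\Phi$, and hence its critical point and critical value, by
at most $C\delta_n$. The earlier passages are unchanged. Since $\Gamma_j(\la;\cdot)$ maps
$\D(0,r)$ into $\D(0,r/4)$, it is $\frac13$-Lipschitz on $\overline\D(0,r/4)$. The function
$R_j(\la;\cdot)$ is $C$-Lipschitz there. Therefore, uniformly in $\la$,
\begin{equation}\label{eq:cauchy}
|p^{n+1}_j-p^n_j|+|f^{n+1}_j-f^n_j|\le C\delta_n\qquad(1\le j\le n).
\end{equation}
With \eqref{eq:exact}, we get $|f^{n+1}_j(\la_n)|\le C\delta_n$ for
$\max(1,n-4)\le j\le n+1$. These passages have distinct types. Theorem~\ref{tm:LS}, applied
with the maps $p^{n+1}_{j+1}$, gives $\la_{n+1}$ with $|\la_{n+1}-\la_n|\le C\delta_n$ at
which \eqref{eq:exact} holds for $n+1$. Since $\sum\delta_n\le C\delta_0$, all the $\la_n$
stay in a compact subset of $\U_\eps$ when $t_0$ is large.

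\emph{The limit.} The sequence $\la_n$ converges to some $\la\in\U_\eps$. By
\eqref{eq:cauchy}, $p^n_j(\la_n)$ converges to some $p_j$, and $p_j=\Gamma_j(\la;p_{j+1})$.
Likewise, $f^n_j(\la_n)$ converges to $R_j(\la;p_{j+1})$. Since $f^{j+5}_j(\la_{j+5})=0$,
\[|R_j(\la;p_{j+1})|\le C\sum_{n\ge j+5}\delta_n\le Ce^{-0.9\,(3/2)^5t_j}\le Ce^{-6t_j}.\]
This is at most $e^{-5t_j}$ when $t_0$ is large.
\end{proof}

\section{The proofs of Theorem~\ref{tm:main} and Corollary~\ref{cor:measure}}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{tm:main}]
We first prove (1) and (2) for the open set $\{F_\la:\la\in\U_\eps\}$.

\emph{A wandering component.} Let $\la_0\in\U_\eps$, and let $\la$ be given by
Proposition~\ref{prop:chain}. It is as close to $\la_0$ as we wish. Write $F=F_\la$ and
$\mathcal B_n=\mathcal B(w_{n-1},p_n,t_n)$, and let $N_n$ be the length of $w_n$. By
Lemma~\ref{lm:box}, $F^{N_n+1}(\mathcal B_n)\subset\mathcal B_{n+1}$, and the diameter of
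$F^m(\mathcal B_1)$ tends to $0$ as $m\to\infty$. So $\mathcal B_1$ lies in a Fatou
component $\Omega$. By the identity principle, all limits of the iterates are constant on
$\Omega$ and on the components which contain its images. Hence any two points of one of
these components have asymptotic orbits.

Fix $q\in\mathcal B_1$, and let $\pi[z:y]=[z]$. The orbit of $q$ stays in a compact set on
which $\pi$ is continuous. The sequence $\pi(F^m(q))$, $m\ge1$, stays within $r_0$ of the
concatenation of the words $w_1,w_2,\dots$.

Suppose that $\Omega$ is not wandering. Then there is $l\ge1$ such that the distance from
$F^m(q)$ to $F^{m+l}(q)$ tends to $0$. Let $m$ be the time at which the orbit reaches
$\mathcal B_n$, where $n$ is so large that $N_n\ge l$. Then $\pi(F^m(q))$ is within $r_0$ of
$\Cr$, while $\pi(F^{m+l}(q))$ is at distance at least $\ga'-r_0$ from $\Cr$. By
\eqref{eq:r0}, these two points are at least $r_0$ apart. Letting $n\to\infty$, we get a
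contradiction.

\emph{Historic behaviour.} It is enough to treat the point $q$. Suppose that the averages of
the Dirac masses at the points $\pi(F^m(q))$ converge to a measure $\nu$. Let
$\ell_n=\lceil t_n/(40\log M)\rceil$. The word $w_n$ is completed before the time
$C(t_1+\dots+t_n)\le C\ell_n$. So the averages over any $\ell_n$ consecutive times inside
$w_n$ also converge to $\nu$. The last $\ell_n$ steps of $w_n$ show that $\nu$ is carried by
the closed $r_0$-neighborhood of $K$. The $\ell_n$ steps along $O$ show that
$\nu(\overline\D(o,r_0))>0$. This contradicts \eqref{eq:r0}, and (1) is proved.

\emph{Attracting cycles.} Let $\la_0\in\U_\eps$, and let $(\om,\xi)$ be a tangency at
$\la_0$ given by Theorem~\ref{tm:tangency}. For large $t$, let $w=w(\xi,\om,t)$, of length
$N$. Then $(w,w)$ is a passage. The contraction $\Gamma(\la;\cdot)$ has a unique fixed point
$p(\la)$, which is holomorphic in $\la$. By \eqref{eq:join1},
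$|R(\la_0;p(\la_0))|\le Ce^{-0.9t}$. Theorem~\ref{tm:LS} gives $\la$ within $Ce^{-0.9t}$ of
$\la_0$ such that $R(\la;p(\la))=0$. By Lemma~\ref{lm:box}, $F_\la^{N+1}$ maps
$\mathcal B(w,p(\la),t)$ into the relatively compact subset $\mathcal B(w,p(\la),3t/2)$.
These sets are biholomorphic to polydisks, so $F_\la^{N+1}$ has an attracting fixed point.
Its period is exactly $N+1$, since only one of its first $N+1$ iterates projects within
$r_0$ of $\Cr$. Thus, for each $n$, the parameters with an attracting cycle of period at
least $n$ form an open and dense subset of $\U_\eps$. Baire's theorem gives (2).

\emph{The set $\W$.} Let $\W$ be the union of all the open sets obtained in this way, as
$g\in\mathcal X$ and the other choices vary, and of their conjugates by automorphisms of
$\P^k$. It satisfies (1) and (2). Letting $\eps\to0$, we see that $F_0\in\overline\W$ for all
small $\ka$. The change of coordinates $y\mapsto\ka^{2/(d-1)}y$ conjugates $F_0$ to
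\[[z:y]\longmapsto\big[G(z):(\ka^{2/(d-1)}H(z)+\ka S(z)\hat y)\,\mathbf e+y^{[d]}\big].\]
Letting $\ka\to0$, we find that $\overline\W$ contains the suspensions of all maps of
$\mathcal X$. The projection from $\Rat_d$ to the moduli space is open, so the last
assertion follows from Theorem~\ref{tm:BE}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
The support of $\mu_\bif$ has positive volume in the moduli space by
\cite[Theorem 1]{AGMV}. Its preimage in $\Rat_d$ thus has positive Lebesgue measure, and
Theorem~\ref{tm:main} applies to every map in this preimage.
\end{proof}

\end{document}
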